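# The Erdős–Graham odd cycle function has polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(k)$ be the least $\ell$ such that every $k$-colouring of the edges of $K_{2^k+1}$ contains a monochromatic odd cycle of length at most $\ell$. In 1973 Erdős and Graham asked how $L(k)$ grows. The best known bounds were $2^{\Omega(\sqrt{\log k})}\le L(k)\le O(k^{3/2}2^{k/2})$. We prove that $ck^{10/23}\le L(k)\le 1440k^2$, so that $L(k)=k^{\Theta(1)}$. We also improve the lower bound on the Shannon capacity of complements of long odd cycles.

## 1. Introduction

The edges of $K_{2^k}$ can be covered by $k$ bipartite graphs, but those of $K_{2^k+1}$ cannot. Erdős and Graham [5] asked how short a monochromatic odd cycle is guaranteed in a $k$-colouring of $K_{2^k+1}$. This is Problem 75 in Chung's list [2] and Problem 609 in the Erdős problems database.

**Previous results.** Day and Johnson [4] proved $L(k)\ge 2^{\Omega(\sqrt{\log k})}$. Girão and Hunter [6] proved $L(k)\le 2^k/k^{1-o(1)}$. Janzer and Yip [8] improved this to $O(k^{3/2}2^{k/2})$ using the Lovász theta function, and showed that no other submultiplicative graph parameter can do substantially better in their argument. Luo and Xu [10] (September 2026) record the bounds of [4] and [8] as the best known.

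We improve both bounds to powers of $k$.

**Theorem 1.** *There is an absolute constant $c>0$ such that for every $k\ge1$,*
$$c\,k^{10/23}\le L(k)\le 1440\,k^2 .$$

This determines $\log L(k)$ up to a constant factor. We do not determine the exact exponent.

The OR-power $G^k$ has vertex set $V(G)^k$, with two sequences adjacent if they are adjacent in some coordinate. For odd $n$, let $\kappa(n)$ be the least $k$ such that $C_n^k$ has a clique with more than $2^k$ vertices. Bohman and Holzman [1] proved $\kappa(n)\le 2^{O(n)}$. Zhu [13] proved $\kappa(n)\le\exp(O(\log^2 n))$, by a construction equivalent to that of [4]. The theta function [9] gives $\kappa(n)=\Omega(\log n)$.

**Theorem 2.** *For odd $n\ge7$ we have $(n-3)/8<\kappa(n)\le O(n^{2.3})$. Consequently the Shannon capacity of the complement of $C_n$ satisfies*
$$\Theta(\overline{C_n})\ge 2+2^{-O(n^{2.3})}.$$

The previous bound, from [13], was $2+2^{-\exp(O(\log^2n))}$.

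Following a question of Alon, Luo and Xu [10] defined $L_r(k)$ as the least $d$ such that every $k$-colouring of $K_{r^k+1}$ has a monochromatic subgraph of diameter at most $d$ and chromatic number greater than $r$. They proved $L_r(k)\ge2^{\Omega(\sqrt{\log k})}$.

**Theorem 3.** *There is an absolute constant $c>0$ such that $L_r(k)\ge ck^{10/23}$ for all $r\ge2$ and $k\ge1$.*

**Methods.** Our proofs have parallels with two devices in the work of Csonka and Simonyi [3] on the Mycielski construction.

The first is *lifting* [3, Lemma 3], which for odd cycles goes back to [1]. One moves the words of a full product clique through the levels of a Mycielskian, so that they stay pairwise adjacent and each acquires a coordinate next to the apex. The all-apex word can then be added. In [3] the lift is steered by a sum of the coordinates. In Section 3 we lift in the generalized Mycielskian of $K_2$, which is an odd cycle, and steer by a recursive system of weighted sums.

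The second is to record the level of a vertex in a new orthogonal direction of a vector colouring [3, proof of Theorem 2]. In Section 2 we do something similar for many level structures at once. We then convert the vectors into subspaces using anticommuting matrices, as in Tsirelson's construction [12], and count dimensions in the spirit of Haemers [7]. The subspaces need only be approximately orthogonal to be linearly independent. This is what allows us to distinguish $2^k+1$ from $2^k$ with only polynomial accuracy.

Beyond elementary linear algebra and probability, the proofs use only the minimax theorem and Hoeffding's inequality.

## 2. Finding short odd cycles

A *level function* of a graph $G$ is a map $f:V(G)\to\mathbb Z$ such that $|f(x)+f(y)|\le1$ for every edge $xy$.

### 2.1 A dimension bound

**Proposition 4.** *Let $G_1,\dots,G_k$ be graphs on a finite set $V$ whose union is complete. Let $c_1,\dots,c_m\ge0$ satisfy $\sum_jc_j\le1$. For each $i$, let $f_{i1},\dots,f_{im}$ be level functions of $G_i$, and put*
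$$\lambda_i(x)=\Big(\sum_{j}c_j^2f_{ij}(x)^2\Big)^{1/2}.$$
*Suppose that all $\lambda_i(x)$ are positive and that $\sum_{i=1}^k1/\lambda_i(x)\le4/5$ for every $x\in V$. Then $|V|\le2^k$.*

**Proof.** *Step 1: the subspaces.* Let $X=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}$. On $H=(\mathbb C^2)^{\otimes m}$ put
$$\gamma_j=Z^{\otimes(j-1)}\otimes X\otimes I^{\otimes(m-j)}\qquad(1\le j\le m).$$
These are pairwise anticommuting Hermitian unitaries of trace zero. Hence
$$\Gamma_i(x)=\sum_jc_jf_{ij}(x)\gamma_j$$
is Hermitian, has trace zero, and satisfies $\Gamma_i(x)^2=\lambda_i(x)^2I$. Its eigenspace $W_i(x)$ for the eigenvalue $\lambda_i(x)$ therefore has dimension $\frac12\dim H$. Let $P_i(x)$ be the orthogonal projection onto $W_i(x)$.

Put $W(x)=\bigotimes_{i=1}^k W_i(x)\subseteq H^{\otimes k}$, so that $\dim W(x)=2^{-k}\dim H^{\otimes k}$. Consider the map
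$$T:\bigoplus_{x\in V}W(x)\to H^{\otimes k},\qquad T\xi=\sum_x\xi_x,$$
where the domain has norm $\|\xi\|^2=\sum_x\|\xi_x\|^2$. It suffices to prove that $T$ is injective.

*Step 2: an exact identity.* For $x,y\in V$ define the following operator on $H$:
$$E_i(x,y)=\frac1{\lambda_i(x)+\lambda_i(y)}\sum_jc_j\sin\Big(\frac\pi2\big(f_{ij}(x)+f_{ij}(y)\big)\Big)\gamma_j .$$
Since the $f_{ij}$ take integer values, $E_i(x,x)=0$.

We have $\sin(\pi a/2)=a$ for $a\in\{-1,0,1\}$. So if $xy$ is an edge of $G_i$, then
$$E_i(x,y)=\frac{\Gamma_i(x)+\Gamma_i(y)}{\lambda_i(x)+\lambda_i(y)},\qquad\text{and hence}\qquad P_i(x)\big(I-E_i(x,y)\big)P_i(y)=0 .$$
Every pair of distinct vertices is an edge of some $G_i$. Therefore, for every $\xi$ in the domain of $T$,
$$\sum_{x,y}\Big\langle\xi_x,\ \bigotimes_{i=1}^k\big(I-E_i(x,y)\big)\,\xi_y\Big\rangle=\|\xi\|^2 .$$
(Inner products are linear in the second argument.)

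For $S\subseteq[k]$, let $E_S(x,y)$ be the tensor product whose $i$th factor is $E_i(x,y)$ for $i\in S$ and $I$ otherwise. Put $Q_S=\sum_{x,y}\langle\xi_x,E_S(x,y)\xi_y\rangle$. Then $Q_\emptyset=\|T\xi\|^2$, and expanding the product gives
$$\|\xi\|^2-\|T\xi\|^2=\sum_{S\ne\emptyset}(-1)^{|S|}Q_S. \tag{1}$$

*Step 3: bounding $Q_S$.* Write $\iota=\sqrt{-1}$. For integers $a,b$ and positive reals $\lambda,\lambda'$,
$$\sin\frac{\pi(a+b)}2=\frac12\sum_{\sigma=\pm1}(-\sigma\iota)\,\iota^{\sigma a}\,\iota^{\sigma b},\qquad \frac1{\lambda+\lambda'}=\int_0^\infty e^{-t\lambda}e^{-t\lambda'}\,dt .$$
Applying these formulas in each factor $i\in S$, we obtain
$$E_S(x,y)=\int_{[0,\infty)^S}g_t(x)g_t(y)\sum_\nu\mu_\nu\,u_\nu(x)u_\nu(y)\,U_\nu\;dt,$$
where $g_t(x)=\exp\big(-\sum_{i\in S}t_i\lambda_i(x)\big)$. Here:

- $\nu$ runs over the choices of a pair $(j_i,\sigma_i)\in[m]\times\{\pm1\}$ for each $i\in S$;
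- the weights $\mu_\nu=\prod_{i\in S}(c_{j_i}/2)$ are nonnegative and have sum at most $1$;
- the scalars $u_\nu(x)=\prod_{i\in S}\iota^{\sigma_if_{ij_i}(x)}$ have modulus $1$;
- $U_\nu$ has factor $-\sigma_i\iota\gamma_{j_i}$ for $i\in S$ and $I$ otherwise, so it is unitary and does not depend on $x,y$.

For a scalar function $g$ on $V$, the vector $g\xi=(g(x)\xi_x)_x$ again lies in the domain of $T$. Thus
$$Q_S=\int\sum_\nu\mu_\nu\big\langle T(g_t\overline{u_\nu}\,\xi),\ U_\nu T(g_tu_\nu\xi)\big\rangle\,dt .$$
By the Cauchy–Schwarz inequality,
$$|Q_S|\le\|T\|^2\int\sum_xg_t(x)^2\|\xi_x\|^2\,dt=\|T\|^2\sum_x\|\xi_x\|^2\prod_{i\in S}\frac1{2\lambda_i(x)}. \tag{2}$$

*Step 4: injectivity.* Put $\delta=e^{2/5}-1<1/2$. By hypothesis, for every $x$,
$$\sum_{S\neq\emptyset}\prod_{i\in S}\frac1{2\lambda_i(x)}=\prod_{i=1}^k\Big(1+\frac1{2\lambda_i(x)}\Big)-1\le\delta .$$
So (1) and (2) give
$$\big|\,\|T\xi\|^2-\|\xi\|^2\big|\le\delta\|T\|^2\|\xi\|^2 .$$
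Maximising over unit vectors gives $\|T\|^2\le1+\delta\|T\|^2$, so $\|T\|^2<2$. It follows that $\|T\xi\|^2\ge(1-2\delta)\|\xi\|^2$ for all $\xi$, and $T$ is injective. ∎

### 2.2 Constructing level functions

The next lemma uses the standard ball-growing argument, which was applied to this problem in [6].

**Lemma 5.** *Let $k,s$ be positive integers. Let $G$ have at most $2^{k+1}$ vertices and no odd cycle of length at most $(4k+2)s$. Then there is a random level function $f:V(G)\to\{-s,\dots,s\}$ such that $\Pr(|f(x)|=s)\ge1/2$ for every vertex $x$.*

**Proof.** There are finitely many such level functions. By the minimax theorem, it suffices to find, for each probability measure $w$ on $V(G)$, one of them with $w(\{x:|f(x)|=s\})\ge1/2$.

All distances $d$ and closed balls $B$ are taken in $G$. Start with $U=V(G)$. While $U\neq\emptyset$, choose $z\in U$ of maximum weight. There is $j\in\{0,\dots,k\}$ with
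$$w\big(U\cap B(z,2s(j+1))\big)\le2\,w\big(U\cap B(z,2sj)\big),$$
since otherwise $w(U)>2^{k+1}w(z)\ge|U|\,w(z)$. Call $K=U\cap B(z,2sj)$ a *cluster* with centre $z_K=z$, and delete $B(z,2s(j+1))$ from $U$.

When the process ends, the clusters have total weight at least $1/2$, and distinct clusters are at distance greater than $2s$. Define
$$f(x)=\begin{cases}(-1)^{d(z_K,x)}\big(s-d(x,K)\big)&\text{if }d(x,K)<s\text{ for some cluster }K,\\0&\text{otherwise.}\end{cases}$$
Then $|f|=s$ on every cluster.

Let $xy$ be an edge with $f(x)\ne0$, and let $K$ be the cluster with $d(x,K)<s$. If $d(y,K)=s$, then $f(y)=0$ and $|f(x)|=1$. Otherwise $d(y,K)<s$, and both $x$ and $y$ lie within distance $2sk+s-1$ of $z_K$. If their distances from $z_K$ were equal, there would be an odd closed walk, and hence an odd cycle, of length less than $(4k+2)s$. So these distances differ by exactly $1$. Then $f(x)$ and $f(y)$ have opposite signs, and their absolute values differ by at most $1$. Thus $f$ is a level function. ∎

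### 2.3 Proof of the upper bound in Theorem 1

Let $s=240k$. Suppose that $K_{2^k+1}$ has colour classes $G_1,\dots,G_k$, none containing an odd cycle of length at most $(4k+2)s$. Since $(4k+2)s\le1440k^2$, it suffices to reach a contradiction.

For $i\in[k]$ and $j=1,2,\dots$, choose level functions $f_{ij}$ of $G_i$ independently, as in Lemma 5. Put
$$Y_i(x)=\Big(\sum_{j:\,|f_{ij}(x)|=s}j^{-3}\Big)^{-1/2}.$$
Let $t$ be a positive integer. If at least $t/4$ of the indices $j\le t$ have $|f_{ij}(x)|=s$, then $Y_i(x)\le2t$. So Hoeffding's inequality gives $\Pr(Y_i(x)>2t)\le e^{-t/8}$. Hence $\Pr(Y_i(x)>u)\le e^{-(u-2)/16}$ for all real $u\ge2$, and therefore
$$\mathbb E\,e^{Y_i(x)/32}\le2e^{1/16}<2.2 .$$
For fixed $x$, the variables $Y_1(x),\dots,Y_k(x)$ are independent. By Markov's inequality,
$$\Pr\Big(\sum_iY_i(x)\ge64k\Big)\le(2.2/e^2)^k<3^{-k}.$$
As $2^k+1\le3^k$, there is an outcome with $\sum_iY_i(x)<64k$ for all vertices $x$. Fix such an outcome.

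Take $c_j=j^{-3/2}/3$, so that $\sum_jc_j<1$. Define $\lambda_i(x)$ as in Proposition 4, but summing over all $j\ge1$. Then $\lambda_i(x)\ge s/(3Y_i(x))$, so
$$\sum_i\frac1{\lambda_i(x)}<\frac{192k}s=\frac45\qquad\text{for every }x.$$
These finitely many strict inequalities remain true if we keep only the indices $j\le m$, for $m$ large enough. Proposition 4 now gives $2^k+1\le2^k$, a contradiction. ∎

### 2.4 Proof of the lower bound on $\kappa(n)$

Write $n=2\ell+1$ and $V(C_n)=\mathbb Z_n$. For each $z$, the map
$$f_z(v)=(-1)^{d(z,v)}\big(\ell-d(z,v)\big)$$
is a level function of $C_n$. Since $d(0,v)+d(\ell,v)\le\ell+1$, we have $|f_0(v)|+|f_\ell(v)|\ge\ell-1$.

Let $V$ be a clique in $C_n^k$, and let $G_i$ consist of the pairs that are adjacent in coordinate $i$. Use the level functions $x\mapsto f_0(x_i)$ and $x\mapsto f_\ell(x_i)$ of $G_i$, with $c_1=c_2=1/2$. Then $\lambda_i(x)\ge(\ell-1)/(2\sqrt2)$.

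If $k\le(\ell-1)/4=(n-3)/8$, then $\sum_i1/\lambda_i(x)\le\sqrt2/2<4/5$. Proposition 4 gives $|V|\le2^k$. ∎

## 3. Colourings without short odd cycles

Fix an integer $R\ge2$, and put $t=\lceil2R\ln(2R)\rceil$. Define $\beta$ by
$$(2/3)^\beta+(1/2)^\beta=1 .$$
Since $(2/3)^{1.3}+(1/2)^{1.3}<0.591+0.407<1$, we have $\beta<1.3$. Hence
$$k_0(R):=2t(2R)^\beta=O(R^{2.3}).$$

The goal of this section is the following lifting statement.

**Proposition 6.** *For every $k\ge k_0(R)$ there are functions $h_1,\dots,h_k:\{\pm1\}^k\to\mathbb R$ such that:*

1. *for all $p\ne p'$ there is $i$ with $p_i\neq p_i'$ and $|h_i(p)-h_i(p')|\le1$;*
2. *for every $p$ there is $i$ with $p_ih_i(p)\le-R$.*

The number $h_i(p)$ will say how far the $i$th letter of $p$ is moved along a path. Property 1 keeps the words pairwise adjacent. Property 2 puts a letter of each word next to the apex.

### 3.1 Gadgets

A *gadget with $m$ bits*, where $m\ge0$, consists of real *offsets* $h_1(x,p),\dots,h_m(x,p)$ and an integer *output* $y(x,p)$. These are defined on all *states* $(x,p)\in\mathbb Z\times\{\pm1\}^m$. We call $x$ the *input*. For an ordered pair of states $(x,p),(x',p')$ and any function $F$ of the state, write $\Delta F=F(x,p)-F(x',p')$.

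- Two states are *confusable* if, for every $i$, $|\Delta h_i|\le1$ implies $p_i=p_i'$.
- A state is *unlifted* if $p_ih_i(x,p)>-R$ for every $i$.

For positive integers $a,b$, a gadget is an *$(a,b)$-amplifier* if it has the following properties.

- **(A1)** Confusable states with $\Delta x=0$ have $p=p'$.
- **(A2)** Confusable states with $\Delta x\le1$ have $\Delta y\le1$.
- **(A3)** In an unlifted state, $x\ge a$ implies $y\ge b$, and $x\le-a$ implies $y\le-b$.

Condition (A2) is one-sided: it applies also when $\Delta x$ is very negative. Using it for both orders of a pair shows that $|\Delta x|\le1$ implies $|\Delta y|\le1$. An $(a,b)$-amplifier is also an $(a,b')$-amplifier for $1\le b'\le b$.

An *$(a,b)$-quantiser* is an $(a,b)$-amplifier whose output depends only on $p$ and which also satisfies:

- **(Q)** Confusable states with $|\Delta x|\le1$ have $\Delta y=0$.

To *compose* two gadgets, give them disjoint sets of bits and use the output of the first as the input of the second. Each bit keeps its offset, and the output is that of the second gadget. Two states of the composite are confusable exactly when the induced states are confusable in both parts. The same holds for being unlifted. The next lemma follows by applying each axiom to the two parts in turn.

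**Lemma 7.** *An $(a,b)$-amplifier followed by a $(b,c)$-amplifier is an $(a,c)$-amplifier. If the second gadget is a quantiser, then so is the composite.* ∎

### 3.2 A quantiser from a weighted sum

**Lemma 8.** *There is an $(R,\lfloor R/2\rfloor)$-quantiser with $t$ bits.*

**Proof.** Let $\rho=1-\frac1{2R}$, so that $\rho^t\le\frac1{2R}$. Given a state $(x,p)$, define
$$z_0=\max(-R,\min(R,x)),\qquad z_j=\rho z_{j-1}+\frac{p_j}2,\qquad h_j=z_{j-1}\qquad(1\le j\le t).$$
Define the output $y$ by
$$S=z_t-\rho^tz_0=\frac12\sum_{j=1}^t\rho^{t-j}p_j,\qquad y=\Big\lfloor\frac{S+1}2\Big\rfloor .$$
It depends only on $p$.

*(A1) and (Q).* Take confusable states with $|\Delta x|\le1$, so that $|\Delta z_0|\le1$. If $|\Delta z_{j-1}|\le1$, then confusability gives $p_j=p_j'$, and so $|\Delta z_j|\le1$. By induction, $p=p'$.

*(A2).* Take confusable states with $\Delta x\le1$, so that $\Delta z_0\le1$. We show by induction that $\Delta z_j\le1$ for all $j$.

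If $p_j\le p_j'$, then $\Delta z_j\le\rho\,\Delta z_{j-1}\le1$. If $p_j>p_j'$, then confusability gives $|\Delta z_{j-1}|>1$. By the induction hypothesis this forces $\Delta z_{j-1}<-1$, so $\Delta z_j=\rho\,\Delta z_{j-1}+1<1$.

Consequently $\Delta S\le1+2R\rho^t\le2$, which gives $\Delta y\le1$.

*(A3).* Take an unlifted state with $x\ge R$, so that $z_0=R$. If $z_{j-1}=R$, then $p_jh_j>-R$ forces $p_j=1$, and so $z_j=\rho R+\frac12=R$. Hence $S=R(1-\rho^t)\ge R-\frac12$, and $y\ge\lfloor R/2\rfloor$.

In the same way, $x\le-R$ gives $S\le-R+\frac12$. Then $y\le\lfloor-R/2+3/4\rfloor\le-\lfloor R/2\rfloor$. ∎

### 3.3 Feedback

The step of Day and Johnson [4] and Zhu [13] spends one new coordinate to lengthen a cycle by an additive constant. The next lemma is a many-valued analogue, in which one quantiser gains a constant factor.

**Lemma 9.** *Let $1\le M\le a$ be integers. If there is a $(2a-M+1,\,M)$-quantiser with $m$ bits, then there is an $(a,\,a+2M)$-amplifier with $m$ bits.*

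**Proof.** Let the quantiser have offsets $h_i$ and output $J(p)$. To a state $(x,p)$ of the new gadget associate the quantiser state $(u,p)$, where
$$u=2x-J(p).$$
Give the new gadget the offsets $h_i(u,p)$ and the output
$$y=x+2J(p).$$
Confusable states have confusable associated states, and unlifted states have unlifted associated states.

Take confusable states with $\Delta x\le1$. We have $\Delta u=2\Delta x-\Delta J$.

- If $\Delta J\ge2$, then $\Delta u\le0$, contradicting (A2) for the quantiser.
- If $\Delta J=1$ and $\Delta x\in\{0,1\}$, then $|\Delta u|=1$, contradicting (Q).

So either $\Delta J\le0$, or $\Delta J=1$ and $\Delta x\le-1$. In both cases $\Delta y=\Delta x+2\Delta J\le1$. This proves (A2).

If $\Delta x=0$, the same conclusion for both orders of the pair gives $\Delta J=0$. Then $\Delta u=0$, so $p=p'$. This proves (A1).

Finally, take an unlifted state with $x\ge a$. If $J\le M-1$, then $u\ge2a-M+1$, and (A3) for the quantiser gives $J\ge M$, a contradiction. So $J\ge M$ and $y\ge a+2M$. The case $x\le-a$ is symmetric. ∎

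**Lemma 10.** *For every integer $a$ with $1\le a\le2R$, there is an $(a,R)$-amplifier with at most $t(2R/a)^\beta-t$ bits.*

**Proof.** We use downward induction on $a$. For $R\le a\le2R$, take the gadget with no bits and output $y=x$.

Let $a<R$, and put
$$M=\lceil a/2\rceil,\qquad a'=2a-M+1,\qquad b=a+2M .$$
Then $M\le\lfloor R/2\rfloor$, $\ 3a/2\le a'\le2R$, and $2a\le b\le2R$.

Compose the $(a',R)$-amplifier given by induction with the quantiser of Lemma 8. The result is an $(a',M)$-quantiser. Lemma 9 turns it into an $(a,b)$-amplifier. Compose this with the $(b,R)$-amplifier given by induction. We obtain an $(a,R)$-amplifier whose number of bits is at most
$$\Big(t\big(\tfrac{2R}{a'}\big)^\beta-t\Big)+t+\Big(t\big(\tfrac{2R}{b}\big)^\beta-t\Big)\le t\big(\tfrac{2R}a\big)^\beta\Big(\big(\tfrac23\big)^\beta+\big(\tfrac12\big)^\beta\Big)-t=t\big(\tfrac{2R}a\big)^\beta-t .$$
This completes the induction. ∎

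### 3.4 Proof of Proposition 6

Take a $(1,R)$-amplifier from Lemma 10. Append one more bit $\varphi$, whose offset is the output of the amplifier. The resulting gadget $D$ has at most $t(2R)^\beta$ bits and has the following properties.

- **(D1)** Confusable states with $|\Delta x|\le1$ have the same $\varphi$. This follows from (A2).
- **(D2)** Confusable states with $\Delta x=0$ are equal. This follows from (A1) and (D1).
- **(D3)** An unlifted state with $x\in\{-1,1\}$ has $\varphi=x$. This follows from (A3).

We now join two copies of $D$ in the pattern of Shannon's code for the pentagon [11]. Let their last bits be $\varphi_1$ and $\varphi_2$, and give them the inputs
$$x_1=\frac{\varphi_2-\varphi_1}2,\qquad x_2=-\frac{\varphi_1+\varphi_2}2 .$$
All offsets are now functions of the full bit string $p$, which has length at most $k_0(R)$.

*Property 1.* Suppose that $p$ and $p'$ induce confusable states in both copies. If exactly one of $\varphi_1,\varphi_2$ differs between them, say $\varphi_i$, then $|\Delta x_i|=1$, contradicting (D1). If both differ, then $\Delta x_1=0$ or $\Delta x_2=0$, again contradicting (D1). So neither differs. Then $\Delta x_1=\Delta x_2=0$, and $p=p'$ by (D2).

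*Property 2.* If $\varphi_1\ne\varphi_2$, then $x_1=-\varphi_1$. If $\varphi_1=\varphi_2$, then $x_2=-\varphi_2$. By (D3), the two states cannot both be unlifted.

To reach exactly $k$ bits, append further bits with offset $0$, on which no other offset depends. Both properties are preserved. ∎

### 3.5 Completing the proofs of Theorems 1 and 2

Let $k\ge k_0(R)$, and take $h_1,\dots,h_k$ from Proposition 6. Truncating each $h_i$ to $[-R,R]$ preserves both properties, so assume $|h_i|\le R$.

Let $v_i(p)$ be the unique integer in the interval
$$\big(R+h_i(p)-1,\ R+h_i(p)+1\big]$$
that is even if $p_i=1$ and odd if $p_i=-1$. Then $v_i(p)\in\{0,\dots,2R+1\}$, and the following hold.

- **(V1)** For $p\ne p'$ there is $i$ with $|v_i(p)-v_i(p')|=1$. Indeed, for the index given by property 1, this difference is odd and less than $3$.
- **(V2)** For every $p$ there is $i$ with $v_i(p)\in\{0,2R+1\}$. Indeed, property 2 gives an index with $(p_i,h_i(p))=(1,-R)$ or $(-1,R)$.

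View $C_{2R+3}$ as the path $0,1,\dots,2R+1$ together with an apex $z$ joined to both ends. By (V1) and (V2), the $2^k$ words $(v_1(p),\dots,v_k(p))$ and the word $(z,\dots,z)$ form a clique of size $2^k+1$ in $C_{2R+3}^k$.

This shows that $\kappa(2R+3)\le\lceil k_0(R)\rceil=O(R^{2.3})$. Cliques in $C_n^k$ are independent sets in the $k$th strong power of $\overline{C_n}$. So, with $\kappa=\kappa(n)$,
$$\Theta(\overline{C_n})\ge(2^\kappa+1)^{1/\kappa}=2+\Omega(2^{-\kappa}/\kappa).$$
Together with Section 2.4, this proves Theorem 2.

Now colour each pair of words in the clique by a coordinate in which they are adjacent. Each colour class has a homomorphism to $C_{2R+3}$, so it has no odd cycle shorter than $2R+3$. Thus $L(k)\ge2R+3$ whenever $k\ge k_0(R)$.

For large $k$ we may take $R=\Omega(k^{10/23})$, and the remaining values of $k$ are covered by decreasing $c$. Together with Section 2.3, this proves Theorem 1. ∎

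### 3.6 Proof of Theorem 3

It suffices to show that $L_r(k)>R$ whenever $k\ge k_0(R)$.

Fix a surjection $\sigma:[r]\to\{\pm1\}$, and apply it to words coordinatewise. For $q\in[r]^k$ put $w_i(q)=v_i(\sigma(q))$. Define a graph $G_i$ on $[r]^k\cup\{z\}$ as follows:

- join $q$ and $q'$ if $q_i\ne q_i'$ and $|w_i(q)-w_i(q')|\le1$;
- join $z$ and $q$ if $w_i(q)\in\{0,2R+1\}$.

These graphs cover all pairs. Pairs containing $z$ are covered by (V2). Pairs with $\sigma(q)\ne\sigma(q')$ are covered by (V1), since the parity of $w_i(q)$ determines $\sigma(q_i)$. A pair with $\sigma(q)=\sigma(q')$ is covered by any $i$ with $q_i\ne q_i'$. Colour each pair by an index that covers it.

Let $F$ be a subgraph of $G_i$ of diameter at most $R$. We show that $F$ is $r$-colourable. The map $q\mapsto q_i$ properly colours $F-z$, so assume $z\in F$.

Every vertex with $w_i=R$ has distance greater than $R$ from $z$ in $G_i$, so it is not in $F$. Thus $F-z$ splits into the parts $w_i<R$ and $w_i>R$, with no edges between them. In each part, all neighbours of $z$ have the same value of $\sigma(q_i)$, so they miss a colour. Permute the colours in one part so that both parts miss the same colour, and give that colour to $z$. ∎
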